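\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\title[Maximal injectivity radius and large balls]{The maximal injectivity radius of hyperbolic three-manifolds, and packings by large balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definition}[para]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}

\newcommand\co{\colon\thinspace}
\newcommand\HH{\mathbb{H}}
\newcommand\maxi{\mathit{max}}
\newcommand\cala{\mathcal{A}}
\newcommand\calp{\mathcal{P}}
\newcommand\calt{\mathcal{T}}
\newcommand\calu{\mathcal{U}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\begin{document}

\begin{abstract}
The B\"or\"oczky--Florian bound $0.85327\ldots$ on the proportion of a closed hyperbolic three-manifold that an embedded ball can occupy is sharp. In every dimension, the optimal density of packings of hyperbolic space by balls of radius $r$ converges as $r\to\infty$ to the optimal density of horoball packings.
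\end{abstract}

\maketitle

For a closed hyperbolic manifold $N$, let $\maxi(N)$ be its maximal injectivity radius: the radius of the largest open ball that embeds in $N$. Let $V(r)$ be the volume of a ball of radius $r$ in $\HH^n$. This paper asks how large $V(\maxi(N))$ can be in proportion to $\vol(N)$, and more generally how densely large balls can be packed.

For surfaces the first question is well understood. Bavard \cite{Bavard} found the maximum of $\maxi$ in each genus. DeBlois extended this to cusped surfaces \cite{DeB_Voronoi} and proved that every local maximum is global \cite{DeB_local}; see also Gendulphe \cite{Gendulphe}. The closed extremal surfaces are tiled by equilateral triangles, and the proportion filled by the disk tends to $3/\pi$ as the genus grows.

In dimension three, B\"or\"oczky and Florian \cite{BF} bounded the density of each ball of a radius-$r$ packing in its Voronoi cell. Their bound comes from the regular tetrahedron of edge length $2r$, and it increases strictly with $r$ to
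\[ \delta_3=\frac{\sqrt3}{2v_3}=0.85327\ldots, \]
where $v_3$ is the volume of the regular ideal tetrahedron. Hence $V(\maxi(N))<\delta_3\vol(N)$. The two-dimensional proofs of sharpness have no analog here: no compact regular tetrahedron tiles $\HH^3$, and closed hyperbolic three-manifolds cannot be deformed. Our main theorem says that the inequality is sharp nonetheless.

\begin{theorem}\label{three}
For each $\epsilon>0$ and all sufficiently large $r$, there is a closed, orientable hyperbolic three-manifold $N$ with $\maxi(N)\geq r$ and $V(r)>(\delta_3-\epsilon)\vol(N)$.
\end{theorem}

Since $V(r)\sim\frac{\pi}{2}e^{2r}$ in dimension three, this gives:

\begin{corollary}\label{sharp}
The supremal density of periodic packings of $\HH^3$ by congruent balls is $\delta_3$. Moreover, among closed hyperbolic three-manifolds $N$,
\[ \sup_{\vol(N)\leq v}\maxi(N)=\frac12\log\left(\frac{\sqrt3\,v}{\pi v_3}\right)+o(1)\qquad\mbox{as } v\to\infty. \]
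\end{corollary}

To our knowledge, the densest packing of $\HH^3$ by congruent balls previously known has density $0.77147\ldots$. It is due to Moln\'ar and Szirmai \cite{MS}, who conjectured that it is optimal. Corollary \ref{sharp} disproves this.

Our second theorem holds in all dimensions. Following Bowen and Radin \cite{BR}, an \textit{invariant packing} of $\HH^n$ is a random family of disjoint open balls or horoballs whose law is isometry-invariant. Its \textit{density} is the probability that it covers a given point. A periodic packing determines an invariant one of the same density. Let $D_n(r)$ be the supremal density of invariant packings by balls of radius $r$, and $D_n(\infty)$ that of invariant packings by horoballs.

\begin{theorem}\label{all n}
For every $n\geq2$, $\lim_{r\to\infty}D_n(r)=D_n(\infty)$.
\end{theorem}

For $n=2$ this follows from the tilings by equilateral triangles; see \cite{Bowen} for more on $D_2$. For $n=3$ the limit is $\delta_3$. For $n=4$ it is at least $0.7164$, by the horoball packings of Kozma and Szirmai \cite{KS}. It is positive for every $n$, since cusped manifolds of finite volume exist. By contrast, the general lower bound $V(r)/V(2r)$ for $D_n(r)$ decays exponentially in $r$, as does its improvement in high dimensions by Gil Fern\'andez, Kim, Liu and Pikhurko \cite{GKLP}.

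We prove both theorems by cutting bounded caps from the horoballs of a packing and reassembling them around a large ball. The cuts are made along a totally geodesic hypersurface whose area is small compared to the ambient volume. Proposition \ref{extend} in Section \ref{covers} shows that the rest of the ball can be accommodated by adding a comparably small volume. Section \ref{caps} shows that a horoball packing supplies caps of each shape in the proportions that a large ball requires. Section \ref{assemble} combines these results. The argument gives no rate of convergence, and for $n\geq4$ it does not produce periodic packings.

Several ingredients are borrowed. Proposition \ref{extend} uses Scott's reflection trick \cite{Scott}, in the form developed by Haglund \cite{Haglund} and Haglund--Wise \cite{HW}. Lemma \ref{combine} is a combination theorem of a familiar kind, compare \cite{BC}. In dimension three we pass to finite covers using a theorem of Bowen and Tucker-Drob \cite{BT}. Frigerio, L\"oh, Pagliantini and Sauer \cite{FLPS} made similar use of it to study simplicial volume, and Bowen \cite{Bowen} first approximated invariant packings of $\HH^2$ by periodic ones.

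\section{Covers via convex hulls}\label{covers}

The main result of this section is Proposition \ref{extend}, which enlarges a cover containing part of a ball to one containing all of it. We write $N_a(K)$ for the closed $a$-neighborhood of $K$. The \textit{depth} of a point with respect to a ball or horoball is its signed distance to the boundary, positive inside. Balls and horoballs are open.

\begin{lemma}\label{balls}
\textup{(1)} If $y$ lies on a geodesic segment in a ball $B$, at distance at least $s$ from both ends, then $y$ has depth at least $\log\cosh s$ in $B$.

\textup{(2)} If two balls meet each other, and each meets a hyperplane $W$, then they have a common point in $N_6(W)$.
\end{lemma}

\begin{proof}
Let $B$ have center $c$ and radius $R$. Along a geodesic $f=\cosh d(c,\cdot)$ satisfies $f''=f$, so $f(y)\cosh s$ is the mean of two values of $f$ on the segment. If $y$ has depth $u$ then $e^{-u}\cosh R\leq f(y)\leq\cosh R/\cosh s$. This proves (1).

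For (2), let $p$ be a common point with $d(p,W)>6$. Let $x$ be its projection to $W$, and let $y\in[x,p]$ be at distance $3$ from $x$. Take $q\in W$ in either ball. The legs of a right triangle lie within $\log(1+\sqrt2)<1$ of its hypotenuse, so $y$ is within $1$ of some $y'\in[p,q]$. This point is at distance at least $2$ from $p$ and $q$, so it has depth at least $\log\cosh2>1$. Thus $y$ lies in both balls.
\end{proof}

A subset of $\HH^n$ is \textit{$\kappa$-quasiconvex} if every segment with endpoints in it lies in its $\kappa$-neighborhood.

\begin{lemma}\label{combine}
There are constants $D>12$ and $\kappa$ with the following property. Let $\calt$ be a connected bipartite graph. To each white vertex $v$ assign a hyperplane $K(v)\subset\HH^n$, and to each black vertex a nonempty convex subset $K(v)$ of a ball $B(v)$. Suppose that:
\begin{itemize}
\item the sets $K(v)$ of adjacent vertices intersect;
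\item distinct neighbors of a black vertex have hyperplanes more than $D$ apart; and
\item distinct neighbors of a white vertex have disjoint balls.
\end{itemize}
Then $K(v)\cap K(v')=\emptyset$ unless $v$ and $v'$ are equal or adjacent, and $K(\calt)=\bigcup_vK(v)$ is $\kappa$-quasiconvex.
\end{lemma}

\begin{proof}
We use two standard facts. First, a convex set at distance $d>0$ from $y$ has visual diameter at most $2\pi e^{-d}$ from $y$. Second, there are $L_0$ and $\kappa_0$ such that a broken geodesic with segments of length at least $L_0$ and angles at least $\pi/2$ has distinct endpoints, and the segment joining these lies within $\kappa_0$ of it.

Let $v_0,\ldots,v_k$ be an embedded path in $\calt$, with $p\in K(v_0)$ and $q\in K(v_k)$. For each black $v_j$ with $0<j<k$, take a segment in $K(v_j)$ from $K(v_{j-1})$ to $K(v_{j+1})$. Let $y_j$ be a point on it equidistant from these hyperplanes. It is at least $D/2$ from each, so by Lemma \ref{balls} it has depth at least $D/2-1$ in $B(v_j)$.

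Consider the broken geodesic from $p$ through the $y_j$ to $q$. The vertex preceding $y_j$ lies in $K(v_{j-1})$ or in $B(v_{j-2})$. This ball meets $K(v_{j-1})$ and misses $B(v_j)$. So the preceding vertex is at least $D/2-1$ from $y_j$, and its direction is within $4\pi e^{1-D/2}$ of the backward direction along the chosen segment. The symmetric statement holds for the following vertex.

For large $D$, the second fact therefore applies whenever some $y_j$ exists, and then $p\neq q$. The only other case with $k\geq2$ is that of two neighbors of a white vertex, whose sets are disjoint by hypothesis. Finally, consecutive vertices of the broken geodesic are joined by at most three segments in $K(\calt)$, so the broken geodesic lies in $N_2(K(\calt))$. We may take $\kappa=\kappa_0+2$.
\end{proof}

\begin{lemma}\label{base}
For each $n\geq2$ there is a closed, orientable hyperbolic manifold $M=\Gamma\backslash\HH^n$ such that:
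\begin{enumerate}
\item $\Gamma$ embeds as a word-quasiconvex subgroup of a finitely generated right-angled Coxeter group $G$; and
\item $M$ contains a closed, connected, two-sided, non-separating, totally geodesic hypersurface $\Sigma$ whose lifts to $\HH^n$ are pairwise more than $D$ apart.
\end{enumerate}
\end{lemma}

\begin{proof}
Millson \cite{Millson} constructed closed, orientable arithmetic manifolds of simplest type with an embedded, two-sided, non-separating totally geodesic hypersurface. Their fundamental groups virtually satisfy (1) and have separable quasiconvex subgroups \cite{BHW,HW}. Property (1) passes to finite covers. Each component of the hypersurface's preimage in a finite cover is non-separating, since its rational homology class has nonzero image.

So we may assume all but the last assertion. Let $\Lambda<\Gamma$ be the stabilizer of a lift $W$ of $\Sigma$. Only finitely many double cosets $\Lambda\gamma\Lambda\neq\Lambda$ have $d(W,\gamma W)\leq D$. Pass to a finite-index subgroup that contains $\Lambda$ and misses them.
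\end{proof}

We fix $M$, $\Sigma$, $G$ and a point $o\in\HH^n$ for the rest of the paper. The letter $C$ will denote constants that depend only on these. For $K\subset\HH^n$ let
\[ E_0(K)=\{\gamma\in\Gamma\,|\,d(\gamma o,K)\leq\operatorname{diam}M\}. \]
The Cayley graph of $G$ is the one-skeleton of a CAT(0) cube complex. Let $E(K)\subset G$ be the convex hull of $E_0(K)$ there, that is, the intersection of the combinatorial half-spaces containing it. The next lemma is essentially due to Haglund \cite{Haglund}.

\begin{lemma}\label{hull}
There is a constant $c_0$ such that for every $\kappa$-quasiconvex $K\subset\HH^n$, $E(K)$ lies within $c_0$ of $E_0(K)$.
\end{lemma}

\begin{proof}
A geodesic of $G$ joining two points of $\Gamma$ stays near $\Gamma$, so it is tracked by a uniform quasigeodesic of $\HH^n$. By the Morse lemma $E_0(K)$ is therefore $\kappa'$-quasiconvex in $G$, with $\kappa'$ independent of $K$.

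Let $w\in E(K)$, and let $e$ be a nearest point of $E_0(K)$. A cubical hyperplane separating $e$ from $w$ also separates $e$ from some $e'\in E_0(K)$, hence from the median $u$ of $e$, $e'$ and $w$. Since $u$ lies on geodesics from $e$ to both $w$ and $e'$, we have $d(u,e)=d(u,E_0(K))\leq\kappa'$. So $d(e,w)$, the number of such hyperplanes, is at most the number of edges in a ball of radius $\kappa'$.
\end{proof}

The following language treats finite covers and invariant packings together. All measure spaces are standard, and we ignore null sets.

\begin{definition}\label{measured}
Let $\Lambda\backslash\HH^n$ be a closed manifold, and let $\Lambda$ act on the right on a finite measure space $(\Omega,\nu)$, preserving $\nu$. The associated \textit{measured cover} is
\[ X=(\Omega\times\HH^n)\,/\,(\omega,\gamma p)\sim(\omega\gamma,p), \]
with volume $\nu(\Omega)\vol(\Lambda\backslash\HH^n)$. It is \textit{finite} if $\Omega$ is a finite set with counting measure; it is then an ordinary, possibly disconnected, cover. Lifting paths with $\omega$ held fixed gives measure-preserving \textit{transport} maps between fibers, and these determine $X$.

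For a measure space $I$ and $U\subset\HH^n$, a \textit{family of lifts} is a measurable map $\phi\co I\times U\to X$ that commutes with projection to the base and with transport along paths in $U$, and preserves measure on each $I\times\{p\}$. It is \textit{embedded} if it is injective.
\end{definition}

A measured cover of a finite cover of $M$ is also a measured cover of $M$, with the same volume. A \textit{hypersurface} in a measured cover $X$ of $M$ will mean a measurable subset $S$ of the preimage of $\Sigma$ that is invariant under transport along $\Sigma$. Its area is the measure of its fiber times $\area(\Sigma)$.

\begin{proposition}\label{extend}
Let $\cala$ be a set of lifts of $\Sigma$ that meet a ball $B\subset\HH^n$. They cut $B$ into convex pieces, which we take closed in $B$. Suppose some pieces are designated as \mbox{\rm joints}, so that each $W\in\cala$ borders exactly one joint. Let $U_0$ be the union of the other pieces, and let $U$ be the union of $U_0$ with the sets $B\cap N_6(W)$, $W\in\cala$.

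Let $S$ be a hypersurface in a measured cover $X$ of $M$, let $I$ be a probability space, and let $\phi\co I\times U\to X$ be an embedded family of lifts. Suppose that for $p\in U_0$, $\phi(i,p)\in S$ if and only if $p$ lies on a member of $\cala$. Then there is a measured cover $Y$ of $M$ with an embedded family of lifts $I\times B\to Y$ and
\[ \vol(Y)\leq\vol(X)+C\Big(\area(S)+\sum_{\mathrm{joints}\ J}\vol N_1(J)\Big). \]
If $X$ is finite and $I$ is a point then $Y$ is finite.
\end{proposition}

\begin{proof}
Let $Q$ be obtained by attaching $I\times J$ to $S$ for each joint $J$, using $\phi$ on $I\times(J\cap W)$ for each $W\in\cala$ that borders $J$. We will embed $Q$ in a small cover $X'$, then join $X$ to $X'$ along $S$.

\smallskip\noindent\textit{Developing $Q$.}
Define a bipartite graph as follows. A white vertex is a pair $(W,\sigma)$, where $W\subset\HH^n$ is a lift of $\Sigma$ and $\sigma\co W\to S$ is a lift of the projection $W\to M$. Its set $K$ is $W$. A black vertex is a triple $(g,i,J)$, where $g\in\Gamma$, $i\in I$ and $J$ is a joint. Its set is $gJ$ and its ball is $gB$. These two vertices are adjacent if $g^{-1}W$ is a member of $\cala$ bordering $J$, and $\sigma(p)=\phi(i,g^{-1}p)$ for $p\in gB\cap W$. The group $\Gamma$ acts on this graph, and $K(\gamma v)=\gamma K(v)$.

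Each component satisfies the hypotheses of Lemma \ref{combine}. The first two hold because a black vertex has exactly one neighbor for each member of $\cala$ bordering its joint. For the third, suppose $(g,i,J)$ and $(g',i',J')$ are adjacent to $(W,\sigma)$ and $gB$ meets $g'B$. By Lemma \ref{balls} there is a point $p\in gB\cap g'B\cap N_6(W)$. Extend $\sigma$ to a lift $\HH^n\to X$. It agrees with $\phi(i,g^{-1}\,\cdot\,)$ on the convex set $gB\cap N_6(W)$, and likewise for $g'$. Hence $\phi(i,g^{-1}p)=\phi(i',g'^{-1}p)$. As $\phi$ is injective and $\Gamma$ acts freely, $i=i'$ and $g=g'$. Then $J=J'$, since $g^{-1}W$ borders only one joint.

\smallskip\noindent\textit{The cover $X'$.}
For a component $\calt$ write $E(\calt)=E(K(\calt))$, and let
\[ \Omega'=\Gamma\backslash\{(\calt,w)\,|\,w\in E(\calt)\}. \]
A standard generator $s$ of $G$ acts on $\Omega'$ on the right, taking $(\calt,w)$ to $(\calt,ws)$ if $ws\in E(\calt)$ and fixing it otherwise. This is an involution. If generators $s$ and $t$ commute then the convex set $E(\calt)$ meets the square $\{w,ws,wt,wst\}$ in a vertex, an edge or the whole square, so their involutions commute. We thus have an action of $G$, and hence of $\Gamma$. Following a geodesic in $E(\calt)$ shows that
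\begin{equation}\label{move}
(\calt,w)\cdot w^{-1}w'=(\calt,w')\qquad\mbox{for } w,w'\in E(\calt).
\end{equation}

We now give $\Omega'$ a measure; in the finite case it will be counting measure. The vertex set carries a $\Gamma$-invariant measure $\mu$, given by that of $I$ for fixed $(g,J)$ and by the fiber measure of $S$ for fixed $W$. The edges form the graphs of countably many $\mu$-preserving partial bijections. Let $P$ be the set of $\Gamma$-orbits of pairs $(v,w)$ with $w\in G$ within $c_0$ of $E_0(K(v))$, measured by $\mu$ times counting measure. Each orbit has a representative with $1\in E_0(K(v))$ and $d(1,w)\leq c_0$. So the measure of $P$ is at most
\begin{equation}\label{cost}
C\,\mu\{v\,|\,d(o,K(v))\leq\operatorname{diam}M\}\leq C\Big(\area(S)+\sum_J\vol N_1(J)\Big).
\end{equation}

Let $\calt_v$ be the component of $v$. By Lemmas \ref{combine} and \ref{hull}, $(v,w)\mapsto(\calt_v,w)$ maps a subset of $P$ onto $\Omega'$. This map is finite-to-one, since the possible sets $K(v)$ form a locally finite family and distinct vertices of a component have distinct sets. Choose a measurable section and give $\Omega'$ the measure of its image. Changing $v$ within its component is piecewise measure-preserving, as is right translation of $w$. Hence this measure is independent of the section and $G$-invariant. Let $X'$ be the resulting measured cover of $M$. Its volume has a bound of the form (\ref{cost}).

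\smallskip\noindent\textit{Embedding $Q$.}
For $p\in K(v)$, choose $\gamma\in\Gamma$ with $d(\gamma o,p)\leq\operatorname{diam}M$ and set
\[ \psi(v,p)=[(\calt_v,\gamma),\gamma^{-1}p]\in X'. \]
This is independent of $\gamma$ by (\ref{move}). It is unchanged on translating $(v,p)$ by $\Gamma$, or on replacing $v$ by a neighbor whose set contains $p$. So $\psi$ descends to a map $Q\to X'$, which commutes with projection and transport and preserves fiber measures.

This map is injective. Indeed, if $\psi(v,p)=\psi(v',p')$ then after translating we may assume that $p=p'$. Using the same $\gamma$ for both gives $\calt_v=\calt_{v'}$. By Lemma \ref{combine}, $v$ and $v'$ are equal or adjacent, so the two pairs give the same point of $Q$.

\smallskip\noindent\textit{Joining the covers.}
Cut $X\sqcup X'$ along $S$ and $\psi(S)$ and reglue crosswise. That is, each time a path crosses $\Sigma$, compose its transport with the involution that exchanges $S$ with $\psi(S)$ and fixes all other points over $\Sigma$. This involution preserves measure and commutes with transport along $\Sigma$. We therefore obtain a measured cover $Y$, of volume $\vol(X)+\vol(X')$.

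Map $I\times B$ to $Y$ by $\psi$ on the joints and by $\phi$ on $U_0$. Away from the members of $\cala$, the images of the joints miss $\psi(S)$ since $\psi$ is injective, and the image of $U_0$ misses $S$ by hypothesis. Along each member of $\cala$ the involution exchanges the two maps. So they form a family of lifts, which is injective off $\bigcup\cala$. Since lifts that agree at a point agree near it, the family is embedded.
\end{proof}

\section{The caps of a horoball packing}\label{caps}

In this section we extract bounded pieces of finitely many shapes from an invariant horoball packing (Proposition \ref{stock}). We then show that pieces of the same shapes account for most of a large ball (Lemma \ref{demand}). Put $h=n-1$, and let $a_h$ be the area of the unit $h$-sphere.

Fix $m\geq2$ and $\eta\in(0,1/4)$. Let $M_m=\Gamma_m\backslash\HH^n$ be the $m$-fold cyclic cover of $M$ dual to $\Sigma$. It consists of $m$ copies of $M$ cut along $\Sigma$. Let $Z$ be one of them. We call the lifts of $Z$ to $\HH^n$ \textit{rooms}, and their boundary hyperplanes \textit{walls}. A wall $W$ borders exactly one room, and $W^+$ denotes the open half-space on its other side.

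\begin{definition}
Let $B$ be a ball or horoball that meets a wall $W$, with center outside the closure of $W^+$ in $\HH^n\cup\partial\HH^n$. We say that $W$ \textit{cuts the cap} $B\cap W^+$ from $B$. The cap's \textit{parameter} is $(x,t)$, where $x$ is the projection of the center to $W$ and the \textit{height} $t>0$ is the depth of $x$. We also regard the parameter as a point of $\partial Z\times(0,\infty)$.
\end{definition}

The height is the maximal depth of a point of $W$. If two walls cut caps from $B$ then their half-spaces both miss its center. They are therefore either nested, or disjoint and more than $D$ apart. In the nested case the heights differ by more than $D$.

For $x\in W$ and $t\in\mathbb{R}$, let $H(x,t)$ be the horoball in which $x$ has depth $t$, centered at the end of the normal ray at $x$ that points away from $W^+$. Let $\beta(t)=\vol(H(x,t)\cap W^+)$.

Let $\lambda$ be the invariant measure on the space of horoballs, normalized so that those containing a given point have measure $1$. In terms of the visual measure $d\xi$ and the depth $t$ at any point, $d\lambda=(h/a_h)e^{-ht}\,d\xi\,dt$. The normal map $W\to\partial\HH^n$ has Jacobian $1$ at $x$, for the visual measure from $x$. So in terms of parameters,
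\[ d\lambda=(h/a_h)\,e^{-ht}\,dx\,dt. \]
We use $\lambda$ also for the measure on $\partial Z\times(0,\infty)$ given by this formula.

For $T>0$ let $\calu_T\subset\partial Z\times(0,T)$ be the set of parameters of maximal caps. That is, for $x\in W$, the pair $(x,t)$ lies in $\calu_T$ if no wall $W'$ with $W^+\subsetneq W'^+$ cuts a cap of height at most $T$ from $H(x,t)$.

\begin{lemma}\label{maximal}
\textup{(1)} The set $\calu_T$ is open. Given a compact subset of it, if distinct walls cut caps with parameters in this subset from a sufficiently large ball, then their half-spaces are disjoint.

\textup{(2)} As $T\to\infty$, $\int_{\calu_T}\beta\,d\lambda\to\vol(M_m)$.
\end{lemma}

\begin{proof}
Suppose either part of (1) fails. After translating by $\Gamma_m$ we obtain a sequence $B_j$ of horoballs, or of balls with radii tending to infinity, from which one wall $W$ cuts caps with parameters $(x_j,t_j)\to(x,t)\in\calu_T$. We also obtain walls $W_j'$, with $W^+\subsetneq W_j'^+$, that cut caps of height at most $T$ from $B_j$.

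The normal ray at $x_j$ meets $W_j'$ within distance $T$, so we may assume that $W_j'=W'$ is constant. The normal ray at $x$ then crosses $W'$ as well. The depth functions of the $B_j$ converge to that of $H(x,t)$, so $W'$ cuts a cap of height at most $T$ from $H(x,t)$. This is a contradiction.

For (2), note that the caps of a horoball with parameters in $\calu_T$ are disjoint. By Fubini's theorem the integral thus equals the integral, over $p$ in a fundamental domain for $\Gamma_m$, of the $\lambda$-measure of the horoballs $H$ having such a cap that contains $p$.

The geodesic flow of $M_m$ is ergodic. So for almost every pair $p\in H$, the ray from $p$ to the center of $H$ enters a room, and hence $p$ lies in a cap of $H$. Once $T$ exceeds its height, $p$ lies in a largest cap of height at most $T$. This cap has parameter in $\calu_T$ unless its height is exactly $T$, which is a null event. Dominated convergence gives (2).
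\end{proof}

Fix $T$ so that the integral in (2) exceeds $(1-\eta)\vol(M_m)$. Choose finitely many disjoint compact sets $\tau\subset\calu_T$, which we call \textit{types}, each with positive measure and null boundary, so that
\begin{equation}\label{most}
\sum_\tau\int_\tau\beta\,d\lambda>(1-\eta)\vol(M_m).
\end{equation}
We take each $\tau$ small enough to lift to a set $\tilde\tau\subset W_\tau\times(0,T)$ for some wall $W_\tau$. Choose $(x_\tau,t_\tau)\in\tilde\tau$ and let
\[ F_\tau=H(x_\tau,t_\tau-\eta)\cap N_6(W_\tau^+). \]
This set is nonempty. The sets $H(x,t)\cap N_6(W_\tau^+)$ are bounded, locally uniformly in $(x,t)$, and depth varies continuously with $(x,t)$. So we may take the types small enough that
\begin{equation}\label{sandwich}
H(x,t-2\eta)\cap N_6(W_\tau^+)\subset F_\tau\subset H(x,t)\qquad\mbox{for all }(x,t)\in\tilde\tau.
\end{equation}

\begin{proposition}\label{stock}
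Suppose $\HH^n$ has an invariant horoball packing of density $\delta>0$. Then there is a measured cover $X$ of $M_m$, with fiber $(\Omega,\nu)$, and there are sets $A_\tau\subset\Omega$ with
\[ \nu(A_\tau)\geq(1-\eta)\,\delta\,\lambda(\tau)\,\nu(\Omega), \]
such that $\bigsqcup_\tau A_\tau\times F_\tau\to X$ is injective. If $n=3$ then $X$ may be taken finite.
\end{proposition}

\begin{proof}
Let $\Omega$ be the space of horoball packings, $\nu$ the given law, and $\calp\cdot\gamma=\gamma^{-1}\calp$. Let $A_\tau$ be the set of packings that contain some $H(x,t)$ with $(x,t)\in\tilde\tau$. By (\ref{sandwich}) a packing contains at most one such horoball. The intensity measure of the packing is invariant, so it is $\delta\lambda$. Hence $\nu(A_\tau)=\delta\lambda(\tau)$.

Injectivity amounts to the following finite list of conditions, with $\gamma\in\Gamma_m$:
\begin{equation}\label{conditions}
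A_\tau\gamma\cap A_{\tau'}=\emptyset\quad\mbox{if } F_\tau\cap\gamma F_{\tau'}\neq\emptyset\mbox{ and }(\tau',\gamma)\neq(\tau,1).
\end{equation}
Suppose $\calp\in A_\tau$, $\gamma^{-1}\calp\in A_{\tau'}$, and $F_\tau$ meets $\gamma F_{\tau'}$. The horoballs of $\calp$ with parameters in $\tilde\tau$ and $\gamma\tilde\tau'$ then meet, so they coincide. The walls $W_\tau$ and $\gamma W_{\tau'}$ cut maximal caps from this horoball, and their half-spaces are within $12<D$ of each other. So the walls and parameters coincide, whence $\tau=\tau'$ and $\gamma=1$.

Now let $n=3$. Then $M_m$ is virtually fibered, by Agol \cite{Agol}. By Bowen and Tucker-Drob \cite{BT}, $\Gamma_m$ therefore has Kechris's property MD \cite{Kechris}. This has the following meaning. Take a probability measure-preserving action, finitely many measurable sets $A_i$, and finitely many group elements $\gamma$. Then there are actions on finite sets, with uniform probability measure $\nu'$ and subsets $A_i'$, for which all the numbers $\nu'(A_i'\gamma\cap A_j')$ are arbitrarily close to $\nu(A_i\gamma\cap A_j)$.

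Apply this to the sets $A_\tau$, the identity, and the elements $\gamma$ in (\ref{conditions}). Then delete from the $A_\tau'$ the arbitrarily small proportion of points that violate (\ref{conditions}).
\end{proof}

Fix $c\in\HH^n$, and let $B_R$ be the ball of radius $R$ about it. Call a wall \textit{selected, of type $\tau$}, if it cuts a cap from $B_R$ with parameter in $\tau$.

\begin{lemma}\label{demand}
For all sufficiently large $R$:
\begin{enumerate}
\item the half-spaces $W^+$ of the selected walls are pairwise more than $D$ apart;
\item there are at most $(1+\eta)\lambda(\tau)V(R)/\vol(M_m)$ selected walls of type $\tau$;
\item the part of $B_R$ outside these half-spaces has volume at most $2\eta V(R)$; and
\item the part of $B_{R+1}$ within $1$ of a room has volume at most $4V(R+1)/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) follows from Lemma \ref{maximal}. For the rest we use two standard consequences of mixing of the geodesic flow, see \cite{EM,PP}.

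The first is that large balls equidistribute in $M_m$. This gives (4), since $\vol N_1(Z)\leq3\vol(M_m)/m$.

The second is that perpendiculars from $c$ to the walls equidistribute. The number with length in $[R-t_2,R-t_1]$ and foot over a given region of $\partial Z$, arriving from a given side, is asymptotic to the integral of $\cosh^h(s)\,ds\,dx/\vol(M_m)$ over that range. Since $V(R)\sim a_he^{hR}/(2^hh)$, it follows that
\[ \frac{1}{V(R)}\sum_Wf(x_W,t_W)\longrightarrow\frac{1}{\vol(M_m)}\int_\tau f\,d\lambda \]
for continuous $f$. Here the sum is over the selected walls of type $\tau$, with parameters $(x_W,t_W)$. Taking $f=1$ gives (2). The volume of a cap of height $t$ in $B_R$ tends to $\beta(t)$, uniformly for $t\leq T$. So taking $f=\beta$ and using (1) and (\ref{most}) gives (3).
\end{proof}

\section{Assembling a ball}\label{assemble}

We now prove Theorems \ref{three} and \ref{all n}. Both rest on the following proposition, in which the caps of a large ball are matched with those from Proposition \ref{stock}.

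\begin{proposition}\label{main}
Suppose $\HH^n$ has an invariant horoball packing of density $\delta>0$, and let $\epsilon>0$. For all sufficiently large $r$ there are a probability space $I$, a measured cover $Y$ of $M$ with $V(r)>(\delta-\epsilon)\vol(Y)$, and an embedded family of lifts $I\times B_r\to Y$. If $n=3$ then $Y$ may be taken finite and $I$ a point.
\end{proposition}

\begin{proof}
Fix $m$ and $\eta$, to be specified at the end, and make the choices of Section \ref{caps}. Let $R=r+2\eta$ and $B=B_r$.

Take $X$ from Proposition \ref{stock}. If $n=3$, let $I$ be a point and replace $X$ by a disjoint union of copies of itself. Otherwise let $I=[0,1]$, and replace $\Omega$ and the $A_\tau$ by their products with an interval, on which $\Gamma_m$ acts trivially. In either case, for large $R$ we can arrange that
\[ (1+3\eta)V(R)\leq\delta\vol(X)\leq(1+4\eta)V(R). \]
Since $(1-\eta)(1+3\eta)\geq1+\eta$, Lemma \ref{demand}(2) shows that $\nu(A_\tau)$ is at least the number of selected walls of type $\tau$. So for these walls $W$ there are measure-preserving injections $f_W\co I\to A_\tau$ with pairwise disjoint images.

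Let $W$ be selected of type $\tau$, with parameter $(x,t)$, and let $g_W\in\Gamma_m$ carry $(x,t)$ into $\tilde\tau$. The center $c$ has depth $r$ in $H(x,t-2\eta)$, so this horoball contains $B$. By (\ref{sandwich}), $g_W$ takes $B\cap N_6(W^+)$ into $F_\tau$. Define
\[ \phi(i,p)=[f_W(i),g_Wp]\in X\qquad\mbox{for } p\in B\cap N_6(W^+). \]
These domains are disjoint for distinct $W$, by Lemma \ref{demand}(1). By Proposition \ref{stock}, $\phi$ is an embedded family of lifts.

We now regard $X$ as a measured cover of $M$ and apply Proposition \ref{extend}. Let $S$ be the preimage of $\partial Z$ in $X$, so that
\[ \area(S)=\frac{2\area(\Sigma)}{m\vol(M)}\,\vol(X). \]
Let $\cala$ be the set of walls that meet $B$ and are either selected or contained in $W^+$ for a selected $W$. The joints are the piece $J_0$ containing $c$, which is $B$ less the selected half-spaces, and the nonempty intersections of $B$ with the rooms contained in these half-spaces.

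Each $W\in\cala$ borders a joint on the side of its room, and a piece that is not a joint on the other side. The set $U$ of Proposition \ref{extend} lies in the domain of $\phi$. Since $\phi$ commutes with projection to $M_m$, we have $\phi(i,p)\in S$ exactly when $p$ lies on a wall. Every wall that meets $U_0$ is in $\cala$. Thus the proposition applies, and it remains to estimate the size of the joints.

The unit neighborhoods of the joints other than $J_0$ are disjoint, and they lie in the set described in Lemma \ref{demand}(4). A point of $N_1(J_0)$ lies either in that set or in $K\cap B_{R+1}$, where $K$ is the complement of the selected half-spaces. As $K$ is star-shaped about $c$, the proportion of $B_s$ that it occupies does not increase with $s$. By Lemma \ref{demand}(3) and (4),
\[ \sum_J\vol N_1(J)\leq\left(2\eta+\frac8m\right)V(R+1)\leq C\left(\eta+\frac1m\right)V(R). \]
The cover $Y$ from Proposition \ref{extend} therefore satisfies
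\[ \frac{\vol(Y)}{V(R)}\leq\frac{1+4\eta}{\delta}\left(1+\frac Cm\right)+C\left(\eta+\frac1m\right). \]
Here $C$ is independent of $m$, $\eta$ and $R$, because Proposition \ref{extend} was applied over $M$. Also $V(R)/V(r)\to e^{2h\eta}$ as $r\to\infty$. Taking $m$ large and $\eta$ small completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Tile $\HH^3$ by regular ideal tetrahedra, and place horoballs symmetrically at the vertices so that they are tangent along each edge. They meet each tetrahedron in four regions of volume $\sqrt3/8$. This packing is preserved by a lattice, so it determines an invariant packing of density $\delta_3$. Proposition \ref{main} gives a finite cover $Y$ of $M$ with an embedded ball of radius $r$ and $V(r)>(\delta_3-\epsilon)\vol(Y)$. Let $N$ be the component containing the ball.
\end{proof}

In particular, the manifolds of Theorem \ref{three} can all be taken to cover a single arithmetic manifold.

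\begin{proof}[Proof of Theorem \ref{all n}]
Let $Y$ be as in Proposition \ref{main}. Choose a point $\omega$ of its fiber at random, and pull back the embedded balls under the map $\HH^n\to Y$, $p\mapsto[\omega,p]$. This gives a random packing with $\Gamma$-invariant law. Translating it by a Haar-random element of $\operatorname{Isom}(\HH^n)/\Gamma$ gives an invariant packing of density $V(r)/\vol(Y)$. Hence $\liminf_{r\to\infty}D_n(r)\geq D_n(\infty)$.

For the reverse inequality, take invariant packings with radii $r_j\to\infty$ whose densities converge to some $\delta$. Identify horoballs, and balls of radius at least $1$, with their depth functions. These form a locally compact space under locally uniform convergence, and each packing is a point process on it. Each compact subset contains boundedly many points of a packing, since the corresponding balls contain disjoint unit balls in a bounded region. So a subsequence converges in law, and its intensity measures converge vaguely.

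The limit is invariant and consists of horoballs. It is a packing, since overlapping is an open condition. Per unit of density, the intensity of an invariant radius-$r$ packing is $\sinh^h(r-t)\,d\xi\,dt/V(r)$, where $\xi$ is the direction of the center from $o$ and $t$ is the depth of $o$. This converges to $\lambda$ as $r\to\infty$. The limit thus has intensity $\delta\lambda$ and density $\delta$, so $\delta\leq D_n(\infty)$.
\end{proof}

\end{document}
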